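\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\oRic}{\overline{\mathrm{Ric}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Breakdown of CMC slicing]
{Breakdown of constant mean curvature slicing in spatially compact vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prescribed mean curvature flow continues as long as its height is controlled. We ask whether this control can fail in a maximal vacuum development. We show that it can, for smooth data on a closed manifold, in every spacetime dimension at least five. In one development there are Cauchy surfaces with mean curvature uniformly as close to $1$ as we please, but none with constant mean curvature. This disproves a conjecture of Dilts and Holst. In another, the constant mean curvature slices stop at a prescribed nonzero value. Hence global existence in constant mean curvature time fails in these dimensions. The examples come from an explicit real analytic vacuum spacetime with a naked singularity. Four dimensional examples with a wave map as source are also given.
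\end{abstract}

\maketitle

\section{Introduction}\label{s-intro}

Spacelike hypersurfaces of constant mean curvature (CMC) have been constructed with elliptic methods by Gerhardt \cite{Gerhardt} and Bartnik \cite{Bartnik84,Bartnik88}, and with prescribed mean curvature flow by Ecker-Huisken \cite{EH}, Ecker \cite{Ecker} and Tam \cite{Tam}. The principle behind the flow method, established for noncompact hypersurfaces in \cite[Theorem 1.2]{Tam}, is that the height with respect to a time function controls the tilt factor, and hence the flow. So the question of existence becomes the question whether the hypersurfaces can run into the edge of the spacetime. This is easily arranged by cutting a piece out of the spacetime. For maximal globally hyperbolic developments with compact Cauchy surfaces, there are the following two conjectures.

\begin{enumerate}
\item[(I)] {\it Global existence in CMC time.} If a maximal vacuum development has a Cauchy surface of constant mean curvature $h_0\ne0$, then it has one of constant mean curvature $h$ for every $h$ with the sign of $h_0$.
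\item[(II)] {\it The Dilts-Holst conjecture} \cite[Conjecture 3.7]{DH}. If a maximal development satisfying the timelike convergence condition has a Cauchy surface whose mean curvature has a fixed sign, then it has a CMC Cauchy surface.
\end{enumerate}

Statement (I) is a weak form of the CMC conjecture, which goes back to Eardley-Smarr \cite{ES}, Marsden-Tipler \cite{MT} and Moncrief-Eardley \cite{ME}; see \cite{Rendall96,Andersson}. It is known, for example, for Gowdy spacetimes on the torus \cite{IM}, in dimension $2+1$ \cite{AMT}, and for flat spacetimes of any dimension \cite{ABBZ}. Rendall \cite{Rendall97} showed that it fails for dust, because of shell crossing. As for (II), spacetimes without CMC Cauchy surfaces were found by Bartnik \cite{Bartnik88} and, in vacuum, by Chru\'sciel-Isenberg-Pollack \cite{CIP}. These examples have no Cauchy surface with mean curvature of one sign. Galloway-Ling \cite{GL} proved (II) in all dimensions for future timelike geodesically complete spacetimes. In this work we show that (I) and (II) are false in vacuum in every spacetime dimension at least five, and that (II) is also false in dimension four.

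We first fix the notation. Let $(N^{n+1},G)$ be a globally hyperbolic spacetime with Ricci tensor $\oRic$. The {\it timelike convergence condition} is that $\oRic(w,w)\ge0$ for timelike $w$. Cauchy surfaces are always smooth and spacelike. If $\nu$ is the future unit normal of a spacelike hypersurface, then $A=\overline\nabla\nu$ is its second fundamental form and $H=\operatorname{tr}A$, so that $H>0$ means expansion. For a constant $h$, the prescribed mean curvature flow is
\begin{equation}\label{e-flow}
\frac{\p}{\p s}\bF=(H-h)\nu ,
\end{equation}
and $M_s$ denotes the hypersurface at time $s$. For $n\ge4$ let
$$
M^n=(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\times \mathbb{T}^{n-4}.
$$
Our first result concerns (II).

\begin{thm}\label{t-none}
For each $n\ge4$ there are smooth vacuum initial data on $M^n$ whose maximal globally hyperbolic development $N$ has the following properties:
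\begin{enumerate}
\item[(i)] there are Cauchy surfaces $S_\e$ whose mean curvatures converge uniformly to $1$ as $\e\to0$;
\item[(ii)] on every Cauchy surface, $\min H<1<\max H$.
\end{enumerate}
In particular, $N$ has Cauchy surfaces with $H>0$ but no CMC Cauchy surface.
\end{thm}

By Hawking's theorem, all past directed timelike curves in this spacetime have finite length. So Conjectures 3.5 and 3.6 of \cite{DH} fail in vacuum as well. Next we turn to (I). CMC time may end at any nonzero value.

\begin{thm}\label{t-stop}
For each $n\ge4$ and $c\ne0$ there are smooth vacuum initial data on $M^n$ whose maximal globally hyperbolic development has the following properties:
\begin{enumerate}
\item[(i)] for some $\eta>0$ and every $h\in(c,c+\eta)$ there is a Cauchy surface with $H\equiv h$;
\item[(ii)] on every Cauchy surface, $\max H>c$.
\end{enumerate}
\end{thm}

Taking $c>0$ and $c<0$, we see that (I) fails both in the expanding and in the collapsing direction. When $c<0$, every future directed timelike curve has finite length, and yet the singularity is not crushing in the sense of \cite{ES}. The flow itself may also be unable to avoid the singularity.

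\begin{thm}\label{t-flow}
In the spacetime of Theorem \ref{t-none}, a solution of \eqref{e-flow} with $h<1$ starting from any Cauchy surface exists for a time at most $n/(1-h)$.
\end{thm}

Finally, in dimension four we have:

\begin{thm}\label{t-four}
There is a smooth Riemannian metric $\hat g$ on $\mS^3$ such that Theorems \ref{t-none}--\ref{t-flow} hold with $n=3$ and $M=\mS^3$, if the vacuum equations are replaced by the Einstein-wave map equations: $\oRic=\Phi^*\hat g$, where $\Phi:N\to(\mS^3,\hat g)$ is a wave map.
\end{thm}

Some comments on the scope and the method are in order. Statement (I) was originally made for four dimensional vacuum spacetimes. That case of (I) and (II) is not settled here. Our data have symmetries, and we make no claim about generic data.

In \cite[\S5.1]{Tam} the flow is studied inside a light cone of Minkowski spacetime, with the hyperboloids as level sets of the time function. Our model contains a similar cone, with hyperbolic space replaced by a Taub-bolt metric \cite{PP,CEJM}. Continuing the cone over such an Einstein metric through the light cone is the ambient metric construction of Fefferman-Graham \cite{FG}. We find one Taub-bolt metric for which the continuation is analytic and reaches the opposite light cone. Its vertex is then a naked singularity. The vacuum naked singularities of An-Zhang \cite{AZ} and Rodnianski and Shlapentokh-Rothman \cite{RSR} are also based on self-similarity, but their data have only finite regularity. That a slicing can run into a naked singularity was observed for dust in \cite{ES}. Here an estimate of the tilt factor of a noncompact maximal hypersurface produces CMC hypersurfaces arbitrarily close to the vertex. After the space is closed up, these serve as barriers. They give the height estimate for \eqref{e-flow} when $h$ is slightly above $c$, and they rule out CMC Cauchy surfaces when $h\le c$.

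The paper is arranged as follows. In section \ref{s-model} we construct the singular spacetime and the CMC hypersurfaces in it. Theorem \ref{t-none} is proved in section \ref{s-none}, Theorems \ref{t-stop} and \ref{t-flow} in section \ref{s-flow}, and Theorem \ref{t-four} in section \ref{s-four}. The appendix contains a comparison lemma used in all the proofs.

\section{A self-similar vacuum spacetime}\label{s-model}

\subsection{Setup and preliminary results}

The function
$$
k(q)=\frac{4(4q+1)\sqrt{q(1+q)}}{8q^2+4q-1}
$$
satisfies $k(\frac58)=\frac{14\sqrt{65}}{37}>3>\frac{44\sqrt{10}}{47}=k(\frac23)$. Fix $q\in(\frac58,\frac23)$ with $k(q)=3$, and let
$$
\beta=\frac1{q(1+2q)},\qquad \alpha=(4-\beta)^{-\frac12},\qquad y_*=\sqrt{1+q}.
$$
Define
\begin{equation}\label{e-PQ}
Q(y)=1+\beta(2y^2-1),\qquad P(y)=1+(1-y^2)(Q-1).
\end{equation}
We have $0<\beta<\frac34$. Hence $P>0$ on $(-y_*,y_*)$, and $P$ has simple zeros at $\pm y_*$. For $|y|\le y_*$,
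\begin{equation}\label{e-bounds}
y^2<\tfrac53,\qquad 2\beta y^2+\tfrac14<Q<3,\qquad P\le 1+\tfrac\beta8<(\tfrac65)^2 .
\end{equation}

Let $L=\mS^3/\mathbb{Z}_3$, where $\mathbb{Z}_3$ acts along the Hopf fibers. In Euler angles, let $g_S=d\theta^2+\sin^2\theta\,d\varphi^2$ and $\sigma=d\psi+\cos\theta\,d\varphi$, where $\psi$ has period $4\pi/3$. For $T\in\R$ and $R>0$ write $y=T/R$. On $\{R>0,\ |y|<y_*\}\times L$ consider
\begin{equation}\label{e-G}
G_0=-dT^2+dR^2+\frac{Q-1}{P}(dT-y\,dR)^2+R^2\gamma_y,
\end{equation}
where $\gamma_y=\alpha^2(g_S+4\alpha^2P\sigma^2)$. The group $U(2)$ acts by isometries, and {\it invariant} will refer to this action. Since $P+y^2(Q-1)=Q$, the vector fields
\begin{equation}\label{e-frame}
E_0=\sqrt Q\,\p_T+j\,\p_R,\quad E_1=f\,\p_R,\quad\text{where}\quad j=\frac{y(Q-1)}{\sqrt Q},\quad f=\sqrt{\frac PQ},
\end{equation}
are orthonormal with $E_0$ timelike. So $G_0$ is a real analytic Lorentz metric. We take $E_0$ to be future pointing. Then $T$ is a time function, and $E_0$ is the unit normal of its level sets. The reflection $T\mapsto-T$ is an isometry, and the dilation $(T,R)\mapsto(\e T,\e R)$ multiplies lengths by $\e$.

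Where $|y|>1$, let $\tau=\sqrt{T^2-R^2}$. Since $dT-y\,dR=R\,dy$, we have
\begin{equation}\label{e-cone}
G_0=-d\tau^2+\tau^2g_+,\qquad g_+=\frac{dy^2}{(y^2-1)^2P}+\frac{\gamma_y}{y^2-1}.
\end{equation}

\begin{lma}\label{l-model}
If the $\psi$-circles are collapsed at $y=\pm y_*$, then $G_0$ extends to a smooth vacuum spacetime $N_0$. On the added sets $\{y=\pm y_*\}\cong(0,\infty)\times\mS^2$, the full contraction of the curvature tensor with itself equals $C\tau^{-4}$ with $C>0$.
\end{lma}

\begin{proof}
For $|y|>1$ let $z=\alpha|y|/\sqrt{y^2-1}$, $w=z^2-\alpha^2$ and $V=wP$. Using $\beta\alpha^2=4\alpha^2-1$, we obtain
$$
g_+=\frac{dz^2}{V}+4\alpha^2V\sigma^2+w\,g_S,\qquad wV=z^4+(1-6\alpha^2)z^2+\alpha^2-3\alpha^4 .
$$
This is the Taub-NUT-anti-de Sitter metric with zero mass parameter \cite{PP,CEJM}. With $'=d/dz$, its Ricci eigenvalues are
$$
\frac{1-zV'-V}{w}-\frac{2\alpha^2V}{w^2}\qquad\text{and}\qquad -\frac{V''}{2}-\frac{zV'}{w}+\frac{2\alpha^2V}{w^2},
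$$
each of multiplicity two. The first is $-3$ because $(wV/z)'=w(1+3w)/z^2$. Their sum is $-6$ because $(wV)''=12w+2$. So $\Ric(g_+)=-3g_+$, and the cone \eqref{e-cone} is Ricci flat. By analyticity, $G_0$ is Ricci flat for all $|y|<y_*$.

Let $\rho$ be the $g_+$-distance to $\{|y|=y_*\}$. Since the zero of $P$ is simple, $|y|$ is a smooth even function of $\rho$. The length $2\alpha^2\sqrt{P/(y^2-1)}$ of $\p_\psi$ is a smooth odd function of $\rho$, and its derivative at $0$ is
$$
\alpha^2|P'(y_*)|\sqrt q=2\alpha^2\beta(4q+1)\sqrt{q(1+q)}=\tfrac12k(q)=\tfrac32 .
$$
As $\psi$ has period $4\pi/3$, the cone angle is $2\pi$. Hence $g_+$ is a smooth metric on the $\R^2$-bundle $X$ over $\mS^2$ of Euler number $\pm3$. This gives $N_0$. Note that $y$, $R$, $T$, and hence $E_0$, are smooth on $N_0$.

The curvature tensor of the cone is $\tau^2$ times the Weyl tensor of $g_+$. The Weyl tensor does not vanish on the zero section of $X$. Indeed, the zero section is a totally geodesic round sphere, so its sectional curvature is not $-1$. The last assertion follows.
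\end{proof}

We call $\{y=-y_*\}$ and $\{y=y_*\}$ the {\it past axis} and the {\it future axis}. The vertex $T=R=0$ is not a point of $N_0$. An invariant hypersurface is generated by a curve in the orbit space. By a {\it past cap} we mean a smooth compact invariant spacelike hypersurface with boundary, generated by a curve from the past axis to an orbit with $|y|<1$. A {\it future cap} is the reflection of a past cap.

\begin{lma}\label{l-causal}
The functions $t=-\tau\cosh\rho$ and $x=\tau\sinh\rho$ on $\{y<-1\}$ extend to an isometry from the orbit space of $\{y<1\}$ onto $\{x\ge0,\ t<x\}$ with the metric $-dt^2+dx^2$. A past cap is a graph $t=w(x)$, $0\le x\le x_1$. If $t_1=w(x_1)$, then the interior of the cap is a Cauchy surface of
$$
W=\{y<1\}\cap\{|t-t_1|<x_1-x\}.
$$
\end{lma}

\begin{proof}
The metric of the orbit space is analytic for $|y|<y_*$ and equals $-d\tau^2+\tau^2d\rho^2$ for $y<-1$. So it is flat, and $(t,x)$ extends as a local isometry. By analytic continuation, $(t,x)$ is homogeneous of degree one and $x^2-t^2=R^2-T^2$. Thus rays go to rays, their polar angle is strictly monotone in $y$, and they are null exactly for $y=\pm1$. This proves the first assertion.

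Along a spacelike curve leaving the past axis, $x$ increases and $t-x$ decreases. So a past cap is a graph with $|w'|<1$ and $w(x)<x$.

Along an inextendible future directed causal curve in $W$, the smooth time function $t$ increases and $|dx|\le dt$. Hence $t\pm x$ are nondecreasing and $t-w(x)$ is strictly increasing. The projection of the curve has a limit at each end. These limits are not in the projection of $W$, since the orbits are compact and the curve has no endpoint in $W$. By the monotonicity of $t\pm x$, the past limit lies on $t-x=t_1-x_1$, the future limit lies on $t=x$ or on $t+x=t_1+x_1$, and neither is $(t_1,x_1)$. So $t-w(x)$ is negative at the past end and positive at the future end. It vanishes exactly once.
\end{proof}

\subsection{CMC hypersurfaces near the vertex}

We begin at the axis.

\begin{lma}\label{l-start}
For $|h|\le1$ there is a smooth invariant spacelike hypersurface with $H\equiv h$ which meets the past axis at $\tau=1$. It is a graph $\tau=\tau(\rho)$ over a fixed interval $[0,\rho_0]$, and it depends continuously on $h$ in $C^1$.
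\end{lma}

\begin{proof}
Let $v(\rho)$ be the volume of the orbit in $(X,g_+)$, and write the future normal of the graph as $-\sqrt{1+u^2}\,\p_\tau+u\tau^{-1}\p_\rho$. With $n=4$, the equation $H=h$ becomes
$$
(vu)'=v\left(n\sqrt{1+u^2}+h\tau\right),\qquad (\log\tau)'=-\frac{u}{\sqrt{1+u^2}},
$$
with $u(0)=0$ and $\tau(0)=1$. Since $v(\rho)^{-1}\int_0^\rho v=O(\rho)$, the integrated equations define a contraction on the unit ball of $C^0[0,\rho_0]$ for $u$, if $\rho_0$ is small. The fixed point is continuous in $h$. As $v$ is a power of $\rho$ times a smooth positive function, $u$ is $C^1$ up to $\rho=0$. So $\tau$ is a $C^2$ function near the zero section of $X$. It is smooth by elliptic regularity.
\end{proof}

Away from the axes, write the unit tangent of the generating curve and the unit normal as
$$
e=\sinh\chi\,E_0+\cosh\chi\,E_1,\qquad \nu=\cosh\chi\,E_0+\sinh\chi\,E_1 .
$$
Thus $\cosh\chi$ is the tilt factor with respect to the time function $T$. By homogeneity, $\dv E_i=h_i(y)/R$ for some functions $h_0,h_1$, and
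$$
H=\dv\nu=e(\chi)+R^{-1}(h_0\cosh\chi+h_1\sinh\chi).
$$
Let a dot denote the derivative along $Re$. By \eqref{e-frame}, the equation $H\equiv c$ is the system
\begin{equation}\label{e-ode}
\left\{
\begin{aligned}
\dot y&=f\,(\sqrt P\sinh\chi-y\cosh\chi),\\
\dot\chi&=cR-h_0\cosh\chi-h_1\sinh\chi,\\
\dot R&=R\,(f\cosh\chi+j\sinh\chi).
\end{aligned}
\right.
\end{equation}
The following is the basic estimate.

\begin{lma}\label{l-tilt}
The maximal hypersurface given by Lemma \ref{l-start} with $h=0$ continues as a solution of \eqref{e-ode} with $c=0$ for all later values of the parameter, and $(y,\chi)\to(0,0)$.
\end{lma}

\begin{proof}
The volume form of $G_0$ is $R^3\,dT\,dR$ times a fixed volume form on $L$. Hence
$$
h_0=(\sqrt Q)'+3j-yj'=\frac{2\beta y^3(Q-1)}{Q^{3/2}},\qquad h_1=3f-yf' .
$$
Since $yQ'\ge0$ and $2\beta y^2\le Q$,
$$
h_1\ge\frac{3P-\frac12yP'}{\sqrt{PQ}}=\frac{3Q-2\beta y^4}{\sqrt{PQ}}\ge(3-y^2)\sqrt{\frac QP}.
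$$
By \eqref{e-bounds}, the quantity $2\beta y^2|Q-1|/Q^2$ is at most $(Q-\frac14)(1-Q)/Q^2\le\frac9{16}$ if $Q\le1$, and at most $(Q-1)/Q\le\frac23$ if $Q\ge1$. Therefore
\begin{equation}\label{e-ratio}
\frac{|h_0|}{h_1}\le|y|\cdot\frac{2\beta y^2|Q-1|}{Q^2}\cdot\frac{\sqrt P}{3-y^2}\le|y|\cdot\frac23\cdot\frac65\cdot\frac34=\frac35|y| .
\end{equation}

For $c=0$ the first two equations of \eqref{e-ode} do not involve $R$. Let
$$
\Lambda=\max\left\{|y|,\tfrac32|\tanh\chi|\right\}.
$$
On the axis $\nu=E_0$, so $\chi\to0$ there. Hence we may start at a point near the axis where $\Lambda=\Lambda_0<y_*$. Since $y_*<\frac32$, the set $\{\Lambda\le\Lambda_0\}$ is compact in $(-y_*,y_*)\times\R$. On this set $f$ and $h_1$ have positive lower bounds.

If $|y|=\Lambda>0$, then $\sqrt P|\tanh\chi|\le\frac45|y|$, so the derivative of $|y|$ is at most $-\frac15f|y|$. If $\frac32|\tanh\chi|=\Lambda>0$, then $|h_0|\le\frac9{10}h_1|\tanh\chi|$ by \eqref{e-ratio}, so the derivative of $|\chi|$ is at most $-\frac1{10}h_1|\sinh\chi|$. Thus the solution stays in $\{\Lambda\le\Lambda_0\}$, and the right derivative of $\Lambda$ is at most $-C^{-1}\Lambda$ for some $C>0$. The lemma follows.
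\end{proof}

\begin{prop}\label{p-caps}
Let $c\in\R$. For small $\e>0$ there are past caps $D_\e^-$ and future caps $D_\e^+$ such that:
\begin{enumerate}
\item[(i)] $D_\e^\pm$ meets its axis at $\tau=\e$;
\item[(ii)] the mean curvature of $D_\e^\pm$ tends to $c$ uniformly as $\e\to0$;
\item[(iii)] all these caps, of both kinds, have the same boundary, and they coincide in a fixed collar of it. The collar is part of an invariant hypersurface with $H\equiv c$ which continues past the boundary, and along which the volume of the orbits has positive outward derivative.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\xi=(y,\chi)$. At $\xi=0$ we have $\dot R/R=f(0)=1$. So near $\xi=0$ the system \eqref{e-ode} can be written as $R\,d\xi/dR=Y(\xi,R)$, where $Y$ is smooth up to $R=0$, $Y(0,0)=0$, and
$$
\p_\xi Y(0,0)=\begin{pmatrix}-1&\sqrt{1-\beta}\\0&-3\end{pmatrix}.
$$
The eigenvalues are less than $-\frac12$. Hence there are an inner product on $\R^2$ and $r_0,R_0>0$ such that
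$$
\langle Y(\xi,R)-Y(\tilde\xi,R),\xi-\tilde\xi\rangle\le-\tfrac12|\xi-\tilde\xi|^2,\qquad |Y(0,R)|<\tfrac12r_0
$$
for $\xi,\tilde\xi$ in the ball $\mathcal B=\{|\xi|\le r_0\}$ and $0\le R\le5R_0$. The orbit volume is a constant multiple of $R^3\sqrt P$. We take $r_0$ so small that in $\mathcal B$ this volume has positive derivative and $|y|<1$. A solution which is in $\mathcal B$ at $R=R'<5R_0$ stays in $\mathcal B$ up to $R=5R_0$. Two such solutions satisfy
\begin{equation}\label{e-contract}
|\xi-\tilde\xi|(R)\le2r_0(R'/R)^{\frac12}.
\end{equation}

By Lemma \ref{l-tilt} and continuous dependence, for small $|h|$ the hypersurface of Lemma \ref{l-start} reaches $\mathcal B$, and $R$ is bounded independently of $h$ until it does. Take $h=c\e$ and dilate by $\e$. This gives a hypersurface with $H\equiv c$ which meets the past axis at $\tau=\e$ and reaches $\mathcal B$ while $R=O(\e)$. Taking $h=-c\e$, dilating and reflecting gives such a hypersurface through the future axis. Over $R_0\le R\le5R_0$ they are graphs $T=u_\e^-(R)$ and $T=u_\e^+(R)$. By \eqref{e-contract} and the differential equation, $u_\e^-$ and $u_\e^+$ converge in $C^\infty$ to the same function $u_0$. The graph of $u_0$ is spacelike with $H\equiv c$.

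Fix a smooth function $\zeta(R)$ equal to $1$ for $R\le2R_0$ and to $0$ for $R\ge3R_0$. Replace $u_\e^\pm$ by $u_0+\zeta(u_\e^\pm-u_0)$, and end the hypersurface at $R=4R_0$. For small $\e$ the result is spacelike and satisfies (i)--(iii).
\end{proof}

\section{Nonexistence}\label{s-none}

For compact sets $\Sigma_1,\Sigma_2$ in a globally hyperbolic spacetime, let $d(\Sigma_1,\Sigma_2)$ be the largest length of a future directed causal curve from $\Sigma_1$ to $\Sigma_2$, or $0$ if there is no such curve. Theorems \ref{t-none}--\ref{t-flow} will all be deduced from the following lemma.

\begin{lma}\label{l-main}
Let $n\ge4$ and $c\in\R$. There are two maximal globally hyperbolic developments $N_c^+$ and $N_c^-$ of smooth vacuum data on $M^n$. Each has Cauchy surfaces $S_\e$, $0<\e\le\e_0$, such that:
\begin{enumerate}
\item[(a)] the mean curvature of $S_\e$ tends to $c$ uniformly as $\e\to0$;
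\item[(b)] $\liminf_{\e\to0}d(\Sigma,S_\e)>0$ for every Cauchy surface $\Sigma$;
\item[(c)] in $N_c^+$, also $\liminf_{\e\to0}d(S_\e,\Sigma)>0$ for every Cauchy surface $\Sigma$;
\item[(d)] in $N_c^-$, all $S_\e$ lie in $I^+(\Sigma_0)$ for one Cauchy surface $\Sigma_0$.
\end{enumerate}
\end{lma}

We first show how Theorem \ref{t-none} follows.

\begin{proof}[Proof of Theorem \ref{t-none}]
Let $c\ne0$, let $\Sigma$ be a Cauchy surface of $N_c^\pm$, and let $a=\max_\Sigma H$ and $b_\e=\min_{S_\e}H$. By (b) and Lemma \ref{l-compare}, for small $\e$,
$$
b_\e\le a,\qquad ab_\e\,d(\Sigma,S_\e)\le n(a-b_\e).
$$
Let $\e\to0$. The first inequality gives $a\ge c$. If $a=c$, then the second gives $d(\Sigma,S_\e)\to0$, contrary to (b). Hence
\begin{equation}\label{e-max}
\max_\Sigma H>c .
\end{equation}
In $N_c^+$ we can argue in the same way with the pair $(S_\e,\Sigma)$, using (c). This gives $\min_\Sigma H<c$. So $N=N_1^+$ has the required properties.
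\end{proof}

To prove Lemma \ref{l-main}, we join two caps without changing the mean curvature.

\begin{lma}\label{l-neck}
There are smooth invariant vacuum data with $H\equiv c$ on the product of an interval with $L$ which, at each of the two ends, continue the collar of Proposition \ref{p-caps} outward.
\end{lma}

\begin{proof}
Consider data with
$$
g=dl^2+r^2\left(e^{2B}g_S+e^{-4B}\sigma^2\right),
$$
where $A$ is diagonal with eigenvalues $\frac c4-3m$, $\frac c4+m+\omega$ (twice) and $\frac c4+m-2\omega$ in the corresponding directions. Here $r,B,m,\omega$ are functions of $l$. The data on the collar have this form. Let $p=r'/r$. The scalar curvature of $g$ is
$$
\mathcal R=r^{-2}\left(2e^{-2B}-\tfrac12e^{-8B}\right)-6p'-12p^2-6B'^2 .
$$
Moreover $H^2-|A|^2=\frac34c^2-12m^2-6\omega^2$ and $\dv A=-(3m'+12pm+6B'\omega)\,dl$. So with $n=4$ the vacuum constraints are
\begin{equation}\label{e-constraints}
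\left\{
\begin{aligned}
r'&=pr,\\
p'&=U(r,B)-\tfrac n2(p^2+m^2)-B'^2-\omega^2,\\
m'&=-npm-2B'\omega,
\end{aligned}
\right.
\end{equation}
where $U=\frac16r^{-2}(2e^{-2B}-\frac12e^{-8B})+\frac18c^2$. The functions $B$ and $\omega$ may be chosen freely.

Let $l=0$ be the boundary of the caps, with $l$ increasing outward. Then $p(0)>0$. Consider first the autonomous system obtained by putting $B\equiv B(0)$ and $\omega\equiv\Omega$, with the initial value $(r,p,m)(0)$. As long as $l\le1$ and $0\le p\le p(0)$, we have $r(0)\le r\le r(0)e^{p(0)}$ and $|m|\le|m(0)|$. Hence $p'\le C-\Omega^2$ with $C$ independent of $\Omega$. Fix $\Omega$ so large that $p$ changes sign before $l=1$. Then $p$ also changes sign for all nearby initial values.

Now keep the original $B,\omega$ for $l\le0$, put $B\equiv B(0)$ and $\omega\equiv\Omega$ for $l\ge l_0$, and interpolate with a cutoff function of $l/l_0$. Then $B'$ and $\omega$ are bounded independently of $l_0$. So the solution of \eqref{e-constraints} changes by $O(l_0)$ on $[0,l_0]$. If $l_0$ is small, it reaches $p=0$ at some $l_1>l_0$. The autonomous system is invariant under $(l,r,p,m)\mapsto(2l_1-l,r,-p,m)$. By uniqueness, $r$ and $m$ are even about $l_1$. Hence the data extend smoothly to $[0,2l_1]$ by reflection.
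\end{proof}

We will use the theorem of Choquet-Bruhat and Geroch \cite{CBG} in the following form, see \cite[Theorem 10.2.2]{Wald}. Smooth data have a maximal globally hyperbolic development. Every globally hyperbolic development of a connected open subset of the data embeds isometrically into it, by a time orientation preserving map which extends the inclusion of that subset.

\begin{proof}[Proof of Lemma \ref{l-main}]
We take $n=4$. For $n>4$, multiply the data and all the sets below by a flat torus. Fix a small $\e_0$. Attach $D_{\e_0}^-$ to one end of the neck in Lemma \ref{l-neck}, and $D_{\e_0}^\pm$ to the other. This gives smooth vacuum data on the double of a disc bundle over $\mS^2$ with odd Euler number, which is $M^4$. Let $N_c^\pm$ be their maximal development.

The caps $D_\e^-$ have the same boundary, so they determine the same region $W$ in Lemma \ref{l-causal}. This region is a development of the interior of $D_{\e_0}^-$. Hence we may regard it as an open subset of $N_c^\pm$. The same holds for the corresponding region $W'$ at the other end. Let $S_\e$ be the closed spacelike hypersurface obtained from the initial surface $S_{\e_0}$ by replacing its caps with $D_\e^-$ and $D_\e^\pm$.

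Consider an inextendible timelike curve in $N_c^\pm$. Each component of its intersection with $W$ meets the interiors of $D_\e^-$ and of $D_{\e_0}^-$ exactly once, and similarly for $W'$. So the curve meets $S_\e$ as often as $S_{\e_0}$, that is, exactly once. Thus $S_\e$ is embedded and is a Cauchy surface. Property (a) follows from Proposition \ref{p-caps}.

Fix a point of the zero section of $X$, and let $\Gamma(t)$, $-\e_0\le t<0$, be the corresponding unit speed timelike curve in the past axis. It lies in $W$ because $|t_1|<x_1$, and $\Gamma(-\e)\in S_\e$. By Lemma \ref{l-model} a scalar curvature invariant is unbounded along $\Gamma$. So $\Gamma$ is future inextendible in $N_c^\pm$. Given a Cauchy surface $\Sigma$, it follows that $\Gamma(t_0)\in I^+(\Sigma)$ for some $t_0<0$. Then $d(\Sigma,S_\e)\ge|t_0|-\e$. This proves (b). The same argument on the future axis in $W'$ proves (c).

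For (d), write $D_\e^-$ as $t=w_\e(x)$, and choose $x_2<x_1$ so that all $w_\e$ agree on $[x_2,x_1]$. Since $|w_\e'|<1$, the part of $D_\e^-$ in the past of $D_{\e_0}^-$ lies in
$$
\{x\le x_2,\ \ w_{\e_0}(x_2)-(x_2-x)\le t\le w_{\e_0}(x)\},
$$
which is a compact subset of $W$. In $N_c^-$ the same is true at the other end. So all $S_\e$ lie in the causal future of one compact set, and we take $\Sigma_0$ in the past of that set.
\end{proof}

\section{Convergence and breakdown of the flow}\label{s-flow}

We use the compact case of the principle recalled in the introduction. It is due to Ecker-Huisken \cite[Theorems 4.1 and 4.2]{EH}; see also \cite[\S\S2--3]{GL}. Suppose $N$ has compact Cauchy surfaces and satisfies the timelike convergence condition. Then \eqref{e-flow} has a solution by Cauchy surfaces $M_s$ on a maximal interval, starting from any given Cauchy surface. If the $M_s$ stay in a compact set, then the solution exists for all $s\ge0$, and a subsequence converges to a Cauchy surface with $H\equiv h$.

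\begin{proof}[Proof of Theorem \ref{t-stop}]
We take $N_c^-$. Part (ii) is \eqref{e-max}. To prove (i), let $\Sigma_0$ be as in Lemma \ref{l-main}(d) and choose a Cauchy surface $\Sigma_1\subset I^-(\Sigma_0)$. Let
$$
\delta=\min_{z\in\Sigma_1}d(\{z\},\Sigma_0)>0 .
$$
Then $d(\{z\},S_\e)\ge\delta$ for all $z\in J^-(\Sigma_1)$ and all $\e$. Choose $\eta>0$ so that $0<n(h-c)<\delta hc$ for $h\in(c,c+\eta)$, and fix such an $h$. By Lemma \ref{l-main}(a), we can choose $\e$ so that $H<h$ on $S_\e$ and $b=\min_{S_\e}H$ satisfies
$$
0<n(h-b)<\delta hb .
$$

Let $M_s$ be the solution of \eqref{e-flow} starting from $S_\e$. By \cite{EH},
$$
\Big(\frac{\p}{\p s}-\Delta\Big)(H-h)=-\big(|A|^2+\oRic(\nu,\nu)\big)(H-h).
$$
So $H\le h$ for all $s$ by the maximum principle, and hence $M_s\subset J^-(S_\e)$. By Lemma \ref{l-compare},
$$
d(M_s,S_\e)\le\frac{n(h-b)}{hb}<\delta .
$$
Therefore $M_s$ does not meet $J^-(\Sigma_1)$. The flow stays in the compact set $J^+(\Sigma_1)\cap J^-(S_\e)$, and we obtain a Cauchy surface with $H\equiv h$.
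\end{proof}

For $h$ below the critical value, the same surfaces force the flow into the singularity.

\begin{proof}[Proof of Theorem \ref{t-flow}]
Suppose the flow exists on $[0,s_1]$ in $N_1^+$, and let $0<\lambda<1-h$. Put $D(s)=d(M_s,S_\e)$ and $b=\min_{S_\e}H$. For small $\e$ we have $b>0$, $b-h>\lambda$ and $D(s_1)>0$, by Lemma \ref{l-main}. The continuous function $D(s)+\lambda s$ attains its maximum over $[0,s_1]$ at some $s_0$, and $D(s_0)\ge D(s_1)>0$.

Suppose $s_0>0$. A geodesic of length $D(s_0)$ leaves $M_{s_0}$ normally at some point $\bF(z,s_0)$ and ends on $S_\e$. At its initial point $H\ge b$, by Lemma \ref{l-compare}. Vary this geodesic so that its initial point is $\bF(z,s)$ and its final point is fixed. By the first variation formula, the derivative of its length at $s_0$ is $-(H-h)<-\lambda$. Hence $D(s)+\lambda s>D(s_0)+\lambda s_0$ for $s$ slightly less than $s_0$, which is impossible.

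So $s_0=0$, and $\lambda s_1<D(0)\le n/b$ by Lemma \ref{l-compare}. Let $\e\to0$ and then $\lambda\to1-h$.
\end{proof}

\section{Examples in dimension four}\label{s-four}

Self-similar wave maps coupled to gravity have been studied by Bizo\'n-Wasserman \cite{BW}. We obtain an explicit one by choosing the spacetime first and reading off the target metric from the Ricci tensor, in the spirit of DeTurck-Koiso \cite{DK}.

\begin{proof}[Proof of Theorem \ref{t-four}]
The Einstein-wave map equations imply the timelike convergence condition. In wave coordinates they form a system of quasilinear wave equations, and the theorem on maximal developments holds for them as in vacuum, see \cite{CB}. The proofs of Lemma \ref{l-main} and of Theorems \ref{t-none}--\ref{t-flow} therefore apply, once we have the analogues of Lemmas \ref{l-model} and \ref{l-causal}, Proposition \ref{p-caps} and Lemma \ref{l-neck}.

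{\it The model.} For small $\delta>0$, consider \eqref{e-G} with $L=\mS^2$, $y\in\R$, and
$$
Q=1-\frac{\delta}{y^2+2},\qquad P=1+(1-y^2)(Q-1),\qquad \gamma_y=\frac{g_S}{1+\delta}.
$$
The symmetry group is now $SO(3)$. Explicitly,
$$
G_0=-dT^2+dR^2-\frac{\delta\,(R\,dT-T\,dR)^2}{(1+\delta)T^2+(2-\delta)R^2}+\frac{R^2g_S}{1+\delta}.
$$
The coefficient of $dR^2$ is even in $R$ and equals $1/(1+\delta)$ at $R=0$. So $G_0$ is smooth on $N_0=\R^4\setminus\{0\}$, and the axes are the two half lines $R=0$. Formulas \eqref{e-frame} and \eqref{e-cone} remain valid. With $w=b^2=1/((1+\delta)(y^2-1))$ we find
$$
g_+=\frac{db^2}{1+b^2-\mu}+b^2g_S,\qquad \mu=\frac{2\delta w}{1+3(1+\delta)w}.
$$
Hence for $|y|>1$,
$$
\oRic=\Ric(g_+)+2g_+=2\frac{d\mu}{dw}\,d\rho^2+\frac{d(w\mu)}{dw}\,g_S .
$$
In terms of $y$, the right side is
$$
\hat g=\frac{4\delta\,dy^2}{(y^2+2)^2P}+\frac{2\delta(2y^2+1)}{(1+\delta)(y^2+2)^2}\,g_S .
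$$
Using $1/|y|$ as radial coordinate near $y=\pm\infty$, where $P\to1+\delta$, we see that $\hat g$ is a smooth Riemannian metric on the sphere $\mS^3$ of rays in $\R^4$. By analyticity $\oRic=\Phi^*\hat g$ on all of $N_0$, where $\Phi$ is the projection to this sphere. By the contracted Bianchi identity, the tension field of $\Phi$ is orthogonal to the image of $d\Phi$. Since $\Phi$ is a submersion, it is a wave map. On the axes the scalar curvature is a positive multiple of $\tau^{-2}$. This replaces Lemma \ref{l-model}. Lemma \ref{l-causal} holds with the same proof.

{\it The caps.} Lemma \ref{l-start} holds with $n=3$, and the solution is also continuous in $\delta\ge0$. The system \eqref{e-ode} holds with functions $h_0,h_1$ which are smooth in $(y,\delta)$, and $h_0(0)=0$ by time reflection. For $\delta=0$ the spacetime is flat, $h_0=0$ and $h_1=2$. Then the maximal hypersurface is $T=-1$, on which $(y,\chi)=(-1/R,0)\to(0,0)$, and the linearization at $(0,0)$ has eigenvalues $-1$ and $-2$. Convergence to a hyperbolic sink persists under small changes of the vector field and of the initial point. So for small $\delta$, which we now fix, Lemma \ref{l-tilt} holds and the eigenvalues are less than $-\frac12$. Proposition \ref{p-caps} follows as before.

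{\it The neck.} Write $\hat g=4\,dB^2+K(B)^2g_S$. Consider data with $g=dl^2+r^2g_S$, where $A$ has eigenvalues $\frac c3-2m$ and $\frac c3+m$ (twice), the map is $(l,z)\mapsto(B(l),z)$ for $z\in\mS^2$, and its normal derivative is $\omega\,\p_B$. The constraints are
$$
\mathcal R+H^2-|A|^2=4B'^2+4\omega^2+2K^2r^{-2},\qquad \dv A=4B'\omega\,dl .
$$
These are \eqref{e-constraints} with $n=3$ and $U=\frac12(1-K^2)r^{-2}+\frac16c^2$. So the proof of Lemma \ref{l-neck} applies. The caps are now balls, and the closed manifold is $\mS^3$.
\end{proof}

\appendix

\section{A comparison lemma}

The following is a quantitative form of the argument of Brill-Flaherty \cite{BF}; see also \cite{MT,Bartnik88}.

\begin{lma}\label{l-compare}
Let $N^{n+1}$ be globally hyperbolic and satisfy the timelike convergence condition. Let $\Sigma_1,\Sigma_2$ be closed spacelike hypersurfaces with mean curvatures $H_1,H_2$, and suppose $D=d(\Sigma_1,\Sigma_2)>0$. Then $D$ is the length of a timelike geodesic from some $p_1\in\Sigma_1$ to some $p_2\in\Sigma_2$ which is normal to both. If $H_1(p_1)\le a$ and $H_2(p_2)\ge b$, then
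$$
b\le a,\qquad bD\le n,\qquad abD\le n(a-b).
$$
\end{lma}

\begin{proof}
A maximizing geodesic exists by compactness and global hyperbolicity. It is normal to both hypersurfaces by the first variation formula. Let $e_1,\dots,e_n$ be a parallel orthonormal frame normal to it, and let $u$ be an affine function on $[0,D]$. Consider variations with fields $ue_i$ and with end points on $\Sigma_1,\Sigma_2$. The sum of the second variations of length is
$$
H_2(p_2)u(D)^2-H_1(p_1)u(0)^2-\int_0^D\big(nu'^2-u^2\,\oRic(e_0,e_0)\big)\le0,
$$
where $e_0$ is the unit tangent. Hence
$$
b\,u(D)^2-a\,u(0)^2\le\frac nD\big(u(D)-u(0)\big)^2 .
$$
The choices $(u(0),u(D))=(1,1)$ and $(0,1)$ give the first two inequalities. If $a>b$, the choice $(b,a)$ gives the third. The case $a=b$ follows by letting $a$ decrease to $b$.
\end{proof}

\end{document}
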